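\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Lie}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}

\begin{document}
\title[Rigidity Theorems for Einstein Manifolds]{Rigidity Theorems for Einstein Manifolds under a Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ricci version of Min-Oo's conjecture holds for small domains in every Einstein manifold, with no restriction on the fill-in. We also prove that Bishop's volume inequality, with rigidity, holds in a Gromov-Hausdorff neighborhood of every closed Einstein manifold, stable or not.
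\end{abstract}
\maketitle

\section{Introduction}

By the positive mass theorem, the Euclidean metric cannot be changed on a compact set while keeping the scalar curvature nonnegative. Min-Oo conjectured an analogue for the hemisphere, and Brendle, Marques and Neves \cite{BMN} disproved it. With the Ricci curvature in place of the scalar curvature the statement is true.

\begin{theorem}[Hang-Wang \cite{HW}]\label{hw}
Let $\Omega$ be the closed unit hemisphere, or a compact smooth domain in the open hemisphere. Let $(M^n,g)$ be compact with $\Ric\ge(n-1)g$. If $\partial M$ is isometric to $\partial\Omega$ and its second fundamental form is at least that of $\partial\Omega$, then $M$ is isometric to $\Omega$.
\end{theorem}

For the scalar curvature only very special metrics can be rigid. Corvino \cite{C} showed that it can be increased by a compactly supported deformation unless the metric is static. Small balls in static spaces, around points where the potential is nonzero, are rigid among $C^2$-close metrics, by Brendle-Marques \cite{BM} for the sphere and Qing-Yuan \cite{QY} in general. Recently Gong-Wei \cite{GW} proved such local rigidity for all proper spherical caps, and Zhang-Zhao \cite{ZZ} removed the closeness assumption for small spherical caps.

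For the Ricci curvature the natural models are all Einstein metrics. However, the extensions of Theorem \ref{hw} known to us, such as \cite{MW,L,GLZ}, keep a model of constant curvature. The proof in \cite{HW} uses functions whose Hessian is a multiple of the metric, and a general Einstein manifold has no nonconstant ones. Our first result holds for every Einstein metric. Throughout the paper $n\ge3$, manifolds are connected, and $\lambda$ is any real number.

\begin{theorem}\label{small}
Let $(N^n,g_0)$ satisfy $\Ric=\lambda g_0$ and let $p\in N$. There is $r>0$ with the following property. Let $\Omega\subset B_r(p)$ be a compact domain with smooth connected boundary, and let $(M^n,g)$ be a compact manifold with boundary $\Sigma$. Suppose
\begin{itemize}
\item $\Ric\ge\lambda g$,
\item there is an isometry $\iota:\Sigma\to\partial\Omega$,
\item $\Pi\ge\iota^*\Pi_0$, where $\Pi$ and $\Pi_0$ are the second fundamental forms of $\Sigma$ and $\partial\Omega$.
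\end{itemize}
Then $(M,g)$ is isometric to $(\Omega,g_0)$.
\end{theorem}

Our sign convention is $\Pi(X,Y)=\langle\nabla_X\nu,Y\rangle$ with $\nu$ the outer unit normal. Nothing is assumed about the topology or the size of $M$. By Corvino's theorem the scalar curvature version of Theorem \ref{small} is false already for $\mathbb{CP}^2$.

We also treat large domains. Write $E_g=\Ric_g-\lambda g$ and let $E'$ be its linearization at $g_0$. We call a symmetric $2$-tensor $T$ on an open set a \emph{potential} if $\int\langle T,E'(k)\rangle\,dv=0$ for all $k$ compactly supported in that set. An \emph{$\varepsilon$-isometry} is a map, not necessarily continuous, which changes distances by at most $\varepsilon$ and has $\varepsilon$-dense image.

\begin{theorem}\label{large}
Let $(N^n,g_0)$ satisfy $\Ric=\lambda g_0$. Let $D\subset N$ be a smoothly embedded closed ball with a smooth positive definite potential on a neighborhood of it. There is $\varepsilon>0$ with the following property. Let $\Omega\subset D$ be a compact domain with smooth connected boundary, and let $(M,g)$ satisfy the three conditions of Theorem \ref{small}. If the identity of $N\setminus\Omega$ extends to an $\varepsilon$-isometry $M\cup_\iota(N\setminus\Omega)\to N$, then $(M,g)$ is isometric to $(\Omega,g_0)$.
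\end{theorem}

This applies to every ball $D$ in a Ricci-flat manifold or in an irreducible symmetric space of noncompact type. Conversely, a rigid domain always carries a nonzero nonnegative potential in a weak sense. Both facts are proved in Section 2.

For closed manifolds no potential is needed, and the volume takes over the role of the boundary data.

\begin{theorem}\label{closed}
Let $(N^n,g_0)$ be closed with $\Ric=\lambda g_0$. There is $\varepsilon>0$ such that every closed manifold $(M^n,g)$ with $\Ric\ge\lambda g$ and $d_{GH}(M,N)<\varepsilon$ satisfies
\[
\lambda\vol(M)\le\lambda\vol(N).
\]
If equality holds, then $\Ric_g=\lambda g$.
\end{theorem}

Thus every positive Einstein metric locally maximizes the volume under its Ricci bound, and every negative one locally minimizes it. For the sphere this is Bishop's theorem, and for hyperbolic manifolds it follows from Besson-Courtois-Gallot \cite{BCG}. For general Einstein metrics, the earlier local comparison theorems known to us use the scalar curvature, assume $C^2$-closeness, and require a stability condition \cite{DWW,Y,DK}. There stability cannot be dropped: the product of two $2$-spheres of curvatures $1+t$ and $1-t$ has the same scalar curvature as the Einstein product and larger volume. When $\lambda=0$ equality always holds in Theorem \ref{closed}, and we obtain the following without any assumption on holonomy.

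\begin{corollary}
A closed Ricci-flat $n$-manifold is not a Gromov-Hausdorff limit of $n$-manifolds with $\Ric\ge0$ and $\Ric\not\equiv0$. In particular, on any closed manifold the Ricci-flat metrics form a union of connected components of the space of metrics with $\Ric\ge0$.
\end{corollary}

The constants $r$ and $\varepsilon$ come from compactness and are not explicit. In particular we do not recover the full range of Theorem \ref{hw}, and we do not address Wang's conjectured sharp bound for the area of a convex boundary \cite{W}.

The proofs rest on one observation. Suppose a map to $N$ fails to be an isometry by $\delta$ in $L^2$. In the Bochner formula for this map, the Hessian and the excess Ricci curvature together form a nonnegative matrix. A positive potential, or the volume condition, forces its integral to be $O(\delta^2)$. So at order $\delta$ the deviation solves the linearized Einstein equation and can be removed. No sign is needed for the second variation, which is why stability plays no role. The use of the Bochner formula for coordinates goes back to Bartnik \cite{B}.

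Section 2 treats the linearized equation and Section 3 the maps. The iteration and the proof of Theorem \ref{closed} are in Section 4. Theorems \ref{small} and \ref{large} are proved in Section 5.

\section{The linearized Einstein equation}

\begin{lemma}\label{examples}
A smooth positive definite potential exists on every Ricci-flat manifold, near each point of every Einstein manifold, and on every irreducible symmetric space of noncompact type of dimension at least three.
\end{lemma}

\begin{proof}
If $\lambda=0$ then $\tr E'(k)$ is a divergence, so $T=g_0$ is a potential. For any $\lambda$, the linearized Bianchi identity says that $E'(k)-\frac12\tr E'(k)\,g_0$ is divergence free. Hence $T=(\Delta f)g_0-2\nabla^2f$ is a potential for every function $f$. Take $f=\frac12\dist(p,\cdot)^2$. Then $T=(n-2)g_0$ at $p$.

On a symmetric space the eigenvalues of $\nabla^2f$ at $\exp_pv$ are $1$, on the flat through $v$, and $b(\alpha(v))$, where $b(t)=t\coth t$ and $\alpha$ runs over the positive roots with multiplicity. We may take $v$ in the closed positive chamber. The function $b$ is increasing and subadditive. The highest root either has multiplicity at least two, or is the sum of two other members of this list of roots. So the largest eigenvalue is less than the sum of the others, which means $T>0$.
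\end{proof}

\begin{proposition}
Let $\Omega$ be a compact smooth domain in an Einstein manifold. Suppose that every metric on $\Omega$ which is $C^\infty$-close to $g_0$ and satisfies the three conditions of Theorem \ref{small} is Einstein. Then the interior of $\Omega$ carries a nonzero potential which is a measure with values in nonnegative tensors.
\end{proposition}

\begin{proof}
There is no $k$ with $k|_{T\partial\Omega}=0$, $E'(k)>0$ on $\Omega$ and $\Pi'(k)>0$, since $g_0+tk$ would violate the assumption. By the Hahn-Banach theorem there are nonnegative tensor valued measures $T$ on $\Omega$ and $\Theta$ on $\partial\Omega$, not both zero, with $T(E'(k))+\Theta(\Pi'(k))=0$ whenever $k|_{T\partial\Omega}=0$.

Suppose $T$ vanishes in the interior. Write $g_0=ds^2+\gamma_s$ near the boundary, with $s\le0$. Taking $k=-s^2\gamma_s$ there gives $\Pi'(k)=0$ and $E'(k)>0$ on $\partial\Omega$, so $T=0$. Taking $k=s\gamma_s$ then gives $\Theta=0$, a contradiction.
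\end{proof}

The next lemma is a unique continuation statement of a known type, see \cite{AHe}.

\begin{lemma}\label{uc}
Let $B'\subset B$ be concentric closed balls, smoothly embedded in an Einstein manifold. If $h\in H^1(B)$ solves $E'(h)=0$ weakly and vanishes outside $B'$, then $h=\Lie_\zeta g_0$ for an $H^2$ vector field $\zeta$ vanishing outside $B'$.
\end{lemma}

\begin{proof}
Dirichlet eigenvalues are strictly monotone in the domain. So after shrinking $B$ slightly we can solve $(\Delta+\lambda)\xi=\dv h-\frac12d\tr h$ with $\xi\in H^2(B)$. Then $k=h-\Lie_\xi g_0$ satisfies $\dv k=\frac12d\tr k$, so $E'(k)=0$ is an elliptic equation for $k$. Since $g_0$ is real analytic \cite{DeK}, so is $k$.

The solutions $Y$ of $\Lie_Yg_0=k$ correspond to the parallel sections $(Y,dY^\flat,1)$ of an analytic connection on $TN\oplus\Lambda^2\oplus\mathbb R$. On a simply connected manifold, local parallel sections of an analytic connection extend globally, as in Nomizu \cite{N}. Hence the solution $-\xi$ on the connected set $B\setminus B'$ extends to a solution $Y$ inside $B$. Take $\zeta=\xi+Y$.
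\end{proof}

Now let $N$ be closed and Einstein, and set
\[
\A(g)=\int_N(R_g-(n-2)\lambda)\,dv_g=\int_N\tr_gE_g\,dv_g+2\lambda\vol(g).
\]
Its first variation is
\begin{equation}\label{first}
D\A(g)(k)=-\int_N\big\langle E_g,\,k-\tfrac12(\tr_gk)g\big\rangle\,dv_g .
\end{equation}
Let $\K$ be the space of divergence free solutions of $E'(k)=0$. The following reduction is of the kind used by Koiso \cite{K} and Simon \cite{S}.

\begin{lemma}\label{LS}
The space $\K$ is finite dimensional. Let $e_l$ be an $L^2$-orthonormal basis. For small $\kappa\in\K$ there are $C^{10}$ metrics $g_\kappa$, equal to $g_0$ at $\kappa=0$, and linear functionals $Z_l(\kappa)$, given by integration against $C^4$ tensors. They depend smoothly on $\kappa$, and with $F(\kappa)=\A(g_\kappa)$ and $a=\nabla F$ they satisfy
\begin{gather}
D\A(g_\kappa)=\sum_la_lZ_l,\qquad Z_l(\partial_ig_\kappa)=\delta_{il},\qquad Z_l(0)=\langle e_l,\cdot\rangle_{L^2},\label{Z}\\
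|F(\kappa)-F(0)|\le C|a(\kappa)|^{1+\beta}\quad\text{for some }\beta>0.\label{loj}
\end{gather}
In particular $|E_{g_\kappa}|\le C|a(\kappa)|$.
\end{lemma}

\begin{proof}
Divergences and $L^2$ products refer to $g_0$. Let $S$ be the space of divergence free tensors. The Hessian $J$ of $\A$ at $g_0$ is symmetric and annihilates Lie derivatives of $g_0$. On tensors with $k(\xi,\cdot)=0$ its symbol is a nonzero multiple of $k-(\tr k)g_0|_{\xi^\perp}$, which is invertible for $n\ge3$. So $J+\dv^*\dv$ is elliptic, and $J$ is Fredholm of index zero on $S$ with kernel $\K$.

The analytic implicit function theorem in $C^{10,\alpha}$ gives $g_\kappa=g_0+\kappa+\psi(\kappa)$, with $\psi\in S\cap\K^\perp$, such that $D\A(g_\kappa)$ vanishes on $S\cap\K^\perp$. Then $F$ is analytic, and \eqref{loj} is the \L{}ojasiewicz inequality.

The $L^2$ gradient of $\A$ at $g_\kappa$ has the form $\sum a_le_l+\dv^*Y$, and it is orthogonal to every $\Lie_Xg_\kappa$. Put $Z_l=e_l+\dv^*Y_l$, where $Y_l$ is determined by requiring $Z_l\perp\Lie_Xg_\kappa$ for all $X$. Here $X$, $Y$ and $Y_l$ are taken orthogonal to the Killing fields of $g_0$. The equation for $Y_l$ is a small perturbation of the invertible equation $\dv\dv^*Y_l=0$, so it has a unique solution, smooth in $\kappa$. Uniqueness also gives $Y=\sum a_lY_l$, and \eqref{Z} follows.
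\end{proof}

\section{Almost isometric maps}

In this section and the next, $(N,g_0)$ is closed and oriented, and $(P^n,g)$ is a smooth closed manifold with an $\varepsilon$-isometry $f:P\to N$. We treat two cases together.

\smallskip
\noindent\textbf{Case A.} The metric $g_0$ is Einstein, $\Ric_g\ge\lambda g$, and $\lambda\vol(P)\ge\lambda\vol(N)$. The metrics $g_\kappa$ are those of Lemma \ref{LS}, and we set $\eta=0$.

\smallskip
\noindent\textbf{Case B.} There are four concentric embedded closed balls $B_1\subset B_2\subset B_3\subset B_4$ in $N$. Near $B_4$ the metric $g_0$ is Einstein and has a positive definite potential $T_0$. The manifold $P$ is obtained by replacing $B_1$ with a piece on which $\Ric_g\ge(\lambda-\eta)g$, where $0\le\eta\le1$. On $N\setminus B_1$ we have $g=g_0$ and $f=\mathrm{id}$. In this case $\kappa=0$ and $a=0$ throughout.

\smallskip
In both cases $P$ has a uniform lower Ricci bound. We use the following standard facts, valid for small $\varepsilon$. See \cite{CC} for (i) and (ii), and \cite{AH} for (iii).
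\begin{enumerate}
\item[(i)] As $\varepsilon\to0$, the image of $dv_g$ under $f$ tends to $dv_{g_0}$. Consequently balls of radius $\rho\le1$ have volume at least $c\rho^n$, and the Sobolev inequality is uniform.
\item[(ii)] There is a homeomorphism $P\to N$ whose distortion tends to $0$ with $\varepsilon$. So $P$ is orientable. In Case A we take $f$ to be this homeomorphism, and orient $P$ so that $\deg f=1$.
\item[(iii)] Let $\varepsilon_j\to0$. Write $v_j\to v$ if $\|v_j-v'\circ f_j\|_{L^2(P_j)}\to\|v-v'\|_{L^2(N)}$ for all continuous $v'$. Every sequence bounded in $H^1$ has a convergent subsequence, with limit in $H^1(N)$. If $v_j\to v$ and the $v_j$ are uniformly bounded, then $u_j=(1-\Delta)^{-1}v_j$ converges to $u=(1-\Delta)^{-1}v$ and $|\nabla u_j|^2\to|\nabla u|^2$.
\end{enumerate}
By (i), a function $w$ with bounded Lipschitz constant satisfies
\begin{equation}\label{sup}
\sup|w|\le C\|w\|_{L^2}^{2/(n+2)}.
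\end{equation}
The gradient estimate for the heat semigroup gives
\begin{equation}\label{grad}
\sup|\nabla(1-\Delta)^{-1}v|\le C\sup|v|.
\end{equation}

For a Lipschitz map $\varphi:P\to(N,g_\kappa)$ define the \emph{defect}
\[
d(\varphi,\kappa)=\|\dist(d\varphi,SO)\|_{L^2(P)},
\]
where $SO$ is the set of orientation preserving linear isometries between the tangent spaces. Fix an embedding $x:N\to\mathbb R^q$ and a tubular projection $\pi$ onto $N$. Differences of maps to $N$ are measured through $x$.

Given a map $\varphi:P\to N$ and $\kappa$, put
\begin{equation}\label{u}
u=(1-\Delta)^{-1}\big((x-\Delta_{g_\kappa}x)\circ\varphi\big).
\end{equation}
In Case A let $U=u$. In Case B let $U=x+\chi(u-x)$ on $N\setminus B_1$ and $U=u$ elsewhere, where $\chi$ is a fixed cutoff equal to $1$ on $B_2$ and supported inside $B_3$. Whenever $U$ takes values close to $x(N)$ we define $\tilde\varphi=\pi\circ U$. By \eqref{grad}, there is a constant $L$, depending only on the fixed data on $N$, such that $\tilde\varphi$ is $L/4$-Lipschitz.

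Call $(\varphi,\kappa)$ \emph{$\varepsilon$-admissible} if $\varphi$ is $L$-Lipschitz of degree one, $\sup\dist(\varphi,f)\le\varepsilon$, $|\kappa|\le\varepsilon$, and, in Case B, $\varphi=\mathrm{id}$ outside $B_3$.

\begin{lemma}\label{start}
As $\varepsilon\to0$, the map $\tilde f$ constructed with $\kappa=0$ is defined, has degree one, and satisfies $\sup\dist(\tilde f,f)\to0$ and $d(\tilde f,0)\to0$.
\end{lemma}

\begin{proof}
By (iii) and \eqref{grad}, $u-x\circ f\to0$ uniformly, and the Gram matrix of $du$ converges to that of $dx$. In Case B, elliptic estimates give $u\to x$ in $C^1$ outside $B_2$, so the same holds for $U$. Thus $d\tilde f$ approaches the linear isometries in $L^2$. The degree is one, since $\tilde f$ is homotopic to $f$ in Case A and is the identity outside $B_3$ in Case B. Hence $\int\det d\tilde f=\vol(N)$. As $\vol(P)\to\vol(N)$, the set where $\det d\tilde f\le0$ has volume tending to zero.
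\end{proof}

The next lemma controls the tension field $\tau=\tr\nabla d\tilde\varphi$. Its proof uses the Piola identity in the manner of Friesecke-James-M\"uller \cite{FJM}; see also \cite{KMS}.

\begin{lemma}\label{smooth}
Let $(\varphi,\kappa)$ be $\varepsilon$-admissible with $d(\varphi,\kappa)\le\delta\le\varepsilon$. If $\varepsilon$ is small, then $\tilde\varphi$ is defined and $C^2$, and
\[
\|\tilde\varphi-\varphi\|_{H^1}+d(\tilde\varphi,\kappa)+\|\tau\|_{L^2}\le C\delta.
\]
\end{lemma}

\begin{proof}
Write $\Delta'=\Delta_{g_\kappa}$. The form $\varphi^*(*dx)$ has exterior derivative $(\Delta'x)(\varphi)\det d\varphi\,dv$. Moreover both $|\varphi^*(*dx)-*d(x\circ\varphi)|$ and $|\det d\varphi-1|$ are at most $C\dist(d\varphi,SO)$. Therefore
\begin{equation}\label{piola}
\|\Delta(x\circ\varphi)-(\Delta'x)\circ\varphi\|_{H^{-1}}\le C\,d(\varphi,\kappa).
\end{equation}
So $w=u-x\circ\varphi$ satisfies $\|w\|_{H^1}\le C\delta$, and it is uniformly small by \eqref{sup}. Also $\Delta u=(\Delta'x)\circ\varphi+w$, and $u$ is $C^2$ by Schauder theory. We claim that
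\begin{equation}\label{U}
\|U-x\circ\varphi\|_{H^1}+\|\Delta U-(\Delta'x)\circ\varphi\|_{L^2}\le C\delta.
\end{equation}

In Case A this has just been shown. In Case B, the map $\pi\circ u$ has defect at most $C\delta$, and by elliptic estimates it tends to the identity in $C^1(N\setminus B_2)$ as $\varepsilon\to0$. Write it there as $\exp v$. Then
\[
\|\Lie_vg_0\|_{L^2(N\setminus B_2)}\le C\delta+o(1)\|v\|_{H^1(N\setminus B_2)}.
\]
Also $\|v\|_{L^2(N\setminus B_3)}\le C\delta$, because $\varphi=\mathrm{id}$ there. Korn's inequality on the connected domain $N\setminus B_2$ gives $\|v\|_{H^1}\le C\delta$. Hence $u-x$ and $x\circ\varphi-x$ are $O(\delta)$ in $H^1(N\setminus B_2)$, and $\Delta(u-x)$ is $O(\delta)$ in $L^2(N\setminus B_2)$. This proves \eqref{U}.

The first two bounds of the lemma follow from \eqref{U}. For the third, we have $\tau=d\pi(\Delta U)+\tr\nabla d\pi(dU,dU)$. Replace $U$ by $x\circ\varphi$, $\Delta U$ by $(\Delta'x)\circ\varphi$, and the Gram matrix of $dU$ by the $g_\kappa$-Gram matrix of $dx$ at $\varphi$. This changes the expression by $O(\delta)$ in $L^2$. The result is the tension field of $\pi\circ x=\mathrm{id}$, which is zero.
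\end{proof}

Let $\varphi:P\to(N,g')$ be $C^2$, where $g'=g_\kappa$. Define sections of $\varphi^*S^2TN$ by
\[
G^{ab}=\langle d\varphi^a,d\varphi^b\rangle,\qquad h^{ab}=g'^{ab}-G^{ab},\qquad
Q^{ab}=\langle\nabla d\varphi^a,\nabla d\varphi^b\rangle+E_g(\nabla\varphi^a,\nabla\varphi^b).
\]
We lower the indices of $h$ with $g'$, so that $g=\varphi^*(g'+h)$ to first order. Note that $Q\ge-\eta G$ wherever $\Ric_g\ge(\lambda-\eta)g$. If a functional on tensors has the form $Z=\int_N\langle Z,\cdot\rangle\,dv_{g'}$, we write $Z(h)=\int_P\langle Z\circ\varphi,h\rangle\,dv_g$. For a symmetric tensor $T$ and a metric $\hat g$ on $N$ put
\[
I_T(\hat g)=\int_NT_{ab}E_{\hat g}^{ab}\,dv_{\hat g},
\]
with indices raised by $\hat g$.

\begin{lemma}\label{bochner}
Suppose $\varphi$ is $C^2$, $L$-Lipschitz and of degree one, with $d(\varphi,\kappa)+\|\tau\|_{L^2}\le C\delta$. Then for every $T\in C^2$,
\begin{equation}\label{main}
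\int_PT_{ab}(\varphi)Q^{ab}\,dv_g=I_T(g')+DI_T(g')(h)+O(\|T\|_{C^2}\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
Integrate the divergence of $T_{ab}(\varphi)(\varphi^a_{ij}\varphi^b_j-\tau^a\varphi^b_i)$, first for smooth data and then by approximation. The Ricci identity gives
\[
\int T_{ab}Q^{ab}=\int\Big(T(\tau,\tau)-\lambda\langle T,G\rangle+R_T(G,G)
+\tfrac12\nabla_cT_{ab}\,\varphi^c_i\nabla_ih^{ab}+\nabla_cT_{ab}\,\tau^aG^{bc}\Big),
\]
where $R_T$ is a quadratic form built from $T$ and the curvature of $g'$. Integrating by parts, the fourth term contributes $-\frac12\int\langle\Delta T,h\rangle+O(\delta^2)$. The fifth contributes
\[
\int(\dv T)_a\tau^a+O(\delta^2)=-\int\langle\nabla\dv T,G\rangle+O(\delta^2).
\]
The right side is therefore $\int_P\big(b\circ\varphi+\langle A\circ\varphi,h\rangle\big)+O(\delta^2)$, where the function $b$ and the tensor $A$ on $N$ depend only on $T$ and $g'$.

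We have $\det d\varphi=1-\frac12\tr h+O(\dist(d\varphi,SO)^2)$. So the degree formula gives
\begin{equation}\label{degree}
\int_Pb\circ\varphi\,dv_g=\int_Nb\,dv_{g'}+\frac12\int_P(b\circ\varphi)\tr h\,dv_g+O(\delta^2).
\end{equation}
Hence $\int T_{ab}Q^{ab}=c+Z(h)+O(\delta^2)$, with a number $c$ and a functional $Z$ depending only on $T$ and $g'$. No curvature assumption has been used. To identify $c$ and $Z$, take $P=N$, $\varphi=\mathrm{id}$ and $g=g'+tk$. The left side is then $I_T(g'+tk)+O(t^2)$, so $c=I_T(g')$ and $Z=DI_T(g')$.
\end{proof}

\section{The proof of Theorem \ref{closed}}

We first show, in both cases, that a small defect can be reduced by a definite factor.

\begin{proposition}\label{improve}
There is $\varepsilon_0>0$ with the following property. Suppose $\varepsilon\le\varepsilon_0$, the pair $(\varphi,\kappa)$ is $\varepsilon_0$-admissible, $0<\delta\le\varepsilon_0$, $d(\varphi,\kappa)\le\delta$ and $\eta\le\delta^2$. Then there are an $L/2$-Lipschitz map $\varphi'$ of degree one, equal to the identity outside $B_3$ in Case B, and $\kappa'$ such that
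\[
d(\varphi',\kappa')\le\delta/4,\qquad\|\varphi'-\varphi\|_{H^1}+|\kappa'-\kappa|\le\delta^{1/2},\qquad|a(\kappa')|\le\delta.
\]
\end{proposition}

\begin{proof}
Suppose not, and take a sequence of counterexamples with $\varepsilon_0\to0$. We omit the index. By Lemma \ref{smooth} we may replace $\varphi$ by $\tilde\varphi$, at the cost of a displacement $O(\delta)$. So $\varphi$ is $L/4$-Lipschitz and satisfies the assumptions of Lemma \ref{bochner}.

\smallskip
\emph{Step 1: the matrix $Q$ is of order $\delta^2$.} In Case B let $P'$ be the complement of $N\setminus B_3$ in $P$. Since $\varphi$ is uniformly close to $f$, we have $\varphi(P')\subset B_4$. Extend $T_0$ smoothly to $N$ and apply \eqref{main}. The integral over $N\setminus B_3$ equals $I_{T_0}(g_0)$. The term $DI_{T_0}(g_0)(h)$ is zero, since $h$ vanishes outside $P'$ and $T_0$ is a potential near $B_4$. Thus $\int_{P'}\langle T_0,Q\rangle=O(\delta^2)$. As $T_0>0$ and $Q\ge-\eta G$ on $P'$, we get
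\begin{equation}\label{Q}
\int_{P'}\big(|Q|+|\nabla d\varphi|^2\big)\,dv_g\le C\delta^2 .
\end{equation}

In Case A put $P'=P$. We first replace $\kappa$ by $\kappa+s$, where $s_l=Z_l(\kappa)(h)=O(\delta)$. The defect and the tension field remain $O(\delta)$. The tensor $h$ changes by $-\sum s_i\,\partial_ig_\kappa\circ\varphi$, up to $O(\delta^2)$ in $L^2$. So by \eqref{Z} and \eqref{degree}, after this change
\begin{equation}\label{orth}
Z_l(\kappa)(h)=O(\delta^2).
\end{equation}

Let $m=\int_P\tr Q$. Since $Q\ge0$, we have $|\int\langle T,Q\rangle|\le Cm\sup|T|$ for every $T$. Take $k=\partial_ig_\kappa$ and $T=k-\frac12(\tr_{g'}k)g'$. By \eqref{first}, $I_T(\hat g)+D\A(\hat g)(k)$ is the integral of an expression linear in $E_{\hat g}$, with coefficients vanishing at $\hat g=g'$. Hence $I_T(g')=-a_i$. For the same reason $DI_T(g')$ differs by $O(|a|)$ from
\[
-D^2\A(g')(k,\cdot)=-\sum_l\big((\partial_ia_l)Z_l+a_l\,\partial_iZ_l\big).
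\]
Now \eqref{main} and \eqref{orth} give $|a|\le C(m+\delta^2+|a|\delta)$, and so
\begin{equation}\label{a}
|a|\le C(m+\delta^2).
\end{equation}

Next take $T=g'$. In the same way, $I_T(\hat g)$ agrees with $\A(\hat g)-2\lambda\vol(\hat g)$ at $g'$, and their derivatives there differ by $O(|a|)$. By \eqref{degree} with $b=1$, we have $\frac12\int\tr h=\vol(P)-\vol(g')+O(\delta^2)$. So \eqref{main} becomes
\[
m=F(\kappa)-2\lambda\vol(P)+O(\delta^2+|a|\delta).
\]
By assumption $2\lambda\vol(P)\ge2\lambda\vol(N)=F(0)$. Thus \eqref{loj} gives $m\le C\delta^2+o(1)|a|$. With \eqref{a} we conclude that $m+|a|\le C\delta^2$. In particular \eqref{Q} holds in Case A too.

\smallskip
\emph{Step 2: the limit of $h/\delta$.} By \eqref{Q}, $h/\delta$ is bounded in $H^1(P)$. Regard it as a matrix valued function through $x$. By (iii), a subsequence converges to an $H^1$ tensor $h_\infty$ on $N$.

Apply \eqref{main} to a fixed smooth $T$, supported inside $B_4$ in Case B. The left side and $I_T(g')$ are both $O(\delta^2)$. Dividing by $\delta$ and passing to the limit gives $DI_T(g_0)(h_\infty)=0$. So $E'(h_\infty)=0$ weakly, on $N$ in Case A and inside $B_4$ in Case B.

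In Case A write $h_\infty=h_0+\Lie_\zeta g_0$ with $h_0$ divergence free. Then $h_0\in\K$, while $h_\infty\perp\K$ by \eqref{orth}. Hence $h_0=0$. In Case B the tensor $h_\infty$ vanishes outside $B_3$, and Lemma \ref{uc} applies. In both cases $h_\infty=\Lie_\zeta g_0$ with $\zeta\in H^2$, and in Case B $\zeta$ vanishes outside $B_3$.

\smallskip
\emph{Step 3: removing the limit.} Choose a smooth vector field $\zeta'$, supported inside $B_3$ in Case B, with $\|h_\infty-\Lie_{\zeta'}g_0\|_{L^2}\le1/10$. Let $\Phi_t$ be its flow. Put $\varphi'=\Phi_\delta\circ\varphi$, and let $\kappa'$ be the current value of $\kappa$. Since $\Phi_\delta^*g'=g'+\delta\Lie_{\zeta'}g'+O(\delta^2)$, the tensor $h'$ of $\varphi'$ satisfies $\|h'\|_{L^2}\le\delta/10+o(\delta)$.

Where $\det d\varphi>0$ we have $\dist(d\varphi',SO)\le|h'|$, because $|\sigma-1|\le|\sigma^2-1|$ for each singular value $\sigma$. Where $\det d\varphi\le0$ we have $\dist(d\varphi,SO)\ge1$. By \eqref{Q} and the Sobolev inequality, $\dist(d\varphi,SO)$ is $O(\delta)$ in $L^{2n/(n-2)}$. So this second set has volume $o(\delta^2)$. Hence $d(\varphi',\kappa')\le\delta/4$ far enough along the sequence.

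The total displacement is $O(\delta)$, we have $|a|=O(\delta^2)$, and the Lipschitz constant of $\Phi_\delta$ tends to $1$. So all the conclusions hold, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
If $N$ is not orientable, we use the homeomorphism in (ii) to pass to the orientation covers, which are again close. Assume $\lambda\vol(M)\ge\lambda\vol(N)$, so that $P=M$ is in Case A. We must show that $g$ is Einstein and that equality holds.

Start with the pair $(\tilde f,0)$ from Lemma \ref{start}, and a small $\delta_0>0$ bounding its defect. Apply Proposition \ref{improve} repeatedly with $\delta_j=2^{-j}\delta_0$. By \eqref{sup}, the $j$-th step moves the map uniformly by at most $C\delta_j^{1/(n+2)}$. So all pairs remain $\varepsilon_0$-admissible if $\varepsilon$ and $\delta_0$ are small.

The pairs converge, uniformly and in $H^1$, to a pair $(\varphi,\kappa)$ with $d(\varphi,\kappa)=0$ and $a(\kappa)=0$. By \eqref{piola} and elliptic regularity $\varphi$ is $C^2$. It is thus a local isometry of degree one, hence an isometry onto $(N,g_\kappa)$. By Lemma \ref{LS}, $g_\kappa$ is Einstein and
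\[
2\lambda\vol(M)=F(\kappa)=F(0)=2\lambda\vol(N).\qedhere
\]
\end{proof}

\section{Nonsmooth metrics and the proofs of Theorems \ref{small} and \ref{large}}

Choose concentric balls $B_1,\dots,B_4$ which contain $D$ in their interiors and lie in the domain of the potential. Replace $N$ by a sphere with a smooth metric which agrees with $g_0$ near $B_4$. Let $P=M\cup_\iota(N\setminus\Omega)$, with the smooth structure given by Fermi coordinates along $\Sigma$. Its metric $g$ is only Lipschitz. We smooth it by Perelman's method \cite{P}.

\begin{lemma}\label{glue}
For every $\eta>0$ there is a smooth metric $g_\eta$ on $P$ with $|g_\eta-g|\le\eta$, which equals $g$ outside the $\eta$-neighborhood of $\Sigma$ and satisfies $\Ric\ge(\lambda-\eta)g_\eta$ in that neighborhood.
\end{lemma}

\begin{proof}
Write $g=ds^2+\gamma_s$, with $s\le0$ on $M$. For $s\le0$ multiply $\gamma_s$ by $1+ts\chi(s)$, where $\chi$ is a cutoff equal to $1$ near $0$ and $t>0$ is small. This changes the curvature arbitrarily little and makes $\Pi>\Pi_0$.

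On $[-\rho,\rho]$ replace $\gamma_s$ by the cubic polynomial in $s$ with the same values and first derivatives at $\pm\rho$. Then $\partial_s^2\gamma=(\Pi_0-\Pi)/\rho+O(1)$, while the other derivatives of order at most two stay bounded. So in this layer
\[
\Ric=\frac1{2\rho}\big((\Pi-\Pi_0)+\tr(\Pi-\Pi_0)\,ds^2\big)+O(1),
\]
which exceeds $\lambda g$ for small $\rho$. The new metric is $C^{1,1}$. The Ricci tensor is affine in the second derivatives, with continuous coefficients. Hence mollifying near $s=\pm\rho$ lowers the bound arbitrarily little.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
The modification of $N$ does not affect short distances near $\Omega$, and a shortest path can be divided into a bounded number of short pieces. So after the modification the identity of $N\setminus\Omega$ still extends to a $C\varepsilon$-isometry $P\to N$. For small $\eta$, the manifold $(P,g_\eta)$ is then in Case B.

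Run the iteration in the proof of Theorem \ref{closed}, using at the $j$-th step a metric $g_\eta$ with $\eta\le\delta_j^2$. Passing between $g$ and $g_\eta$ changes the defect and the Lipschitz constant by $O(\eta)$. The factors $1/4$ and $1/2$ in Proposition \ref{improve} leave room for this. In the limit we obtain a Lipschitz map $\varphi:(P,g)\to N$ of degree one, equal to the identity outside $B_3$, with $d\varphi\in SO$ almost everywhere.

By \eqref{piola}, applied locally, $\varphi$ is a smooth orientation preserving local isometry away from $\Sigma$. Since $N\setminus\Omega$ is connected, $\varphi$ is the identity there, and $\varphi|_\Sigma=\iota$. Every point off $\partial\Omega$ has exactly one preimage, because the degree is one. So the interior of $M$ is mapped into $\Omega$. Its image is open, and therefore misses $\partial\Omega$. Thus $\varphi$ maps the interior of $M$ isometrically onto the interior of $\Omega$, and $M$ is isometric to $\Omega$.
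\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
By Lemma \ref{examples} we can fix a ball $D$ about $p$ as in Theorem \ref{large}. The constant $\varepsilon$ there does not depend on $\Omega$. Let $W\subset P$ be the complement of $N\setminus B_r(p)$. It suffices to show that the diameter of $W$ in $P$ tends to zero as $r\to0$, uniformly in $\Omega$ and $M$. Indeed, the map which is the identity on $N\setminus\Omega$ and sends $M$ to $p$ is then an $\varepsilon$-isometry. By Lemma \ref{glue} we may assume that $P$ is smooth, with a uniform lower Ricci bound.

Fix a point $z$ at a small distance $r_0$ from $p$, with $4r_0$ less than the injectivity radius at $z$, and fix $\rho\in(0,r_0)$. Suppose some point of $W$ has distance at least $\rho$ from $\partial B_r(p)$. Then some $y\in W$ has distance exactly $\rho$, and $B_\rho(y)\subset W$.

A minimizing geodesic from $z$ to a point of $B_\rho(y)$ first meets $\partial B_r(p)$ after a length at most $r_0+Cr$. Until then it is a geodesic of $N$. So its initial direction lies in a set of measure $O(r^{n-1})$, and Bishop's comparison gives $\vol B_\rho(y)\le Cr^{n-1}$. On the other hand $B_{4r_0}(y)$ contains $B_{r_0/2}(z)$. By the Bishop-Gromov inequality, $\vol B_\rho(y)$ has a positive lower bound independent of $r$. This is impossible for small $r$. Hence $W$ has diameter at most $2\rho+Cr$. Since $\rho$ was arbitrary, the proof is complete.
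\end{proof}

\end{document}
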